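\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\et}{\text{\'et}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Z}{\mathbb{Z}}
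\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title[\'Etale cohomology of the Fargues--Fontaine curve]{\'Etale cohomology of the Fargues--Fontaine curve: comparison in families, duality and the Euler--Poincar\'e formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the algebraic and the adic Fargues--Fontaine curve over an arbitrary affinoid perfectoid base have the same \'etale cohomology, for every torsion sheaf. Over an algebraically closed field, we prove that the cohomology of a constructible sheaf is finite and satisfies Poincar\'e duality. We compute its Euler characteristic by a formula which combines those of Tate and of Grothendieck--Ogg--Shafarevich. All results are unconditional and include $p$-torsion coefficients. As an application, we determine the torsion in the Picard group of every ramified covering of the curve.
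\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a finite extension $E$ of $\Q_p$, with uniformizer $\pi$ and residue field $\mathbb F_q$. Let $S=\Spa(R,R^+)$ be an affinoid perfectoid space over $\mathbb F_q$, with pseudo-uniformizer $\varpi$. The adic Fargues--Fontaine curve over $S$ is
$$
X_S^{\ad}=\cY_S/\varphi^{\Z},\qquad \cY_S=\Spa W_{\cO_E}(R^+)\smallsetminus V(\pi[\varpi]).
$$
Its algebraic counterpart is the scheme
$$
X_S=\Proj P,\qquad P=\bigoplus_{m\geq0}P_m(R),\qquad P_m(R)=H^0(X_S^{\ad},\cO(m))=\cO(\cY_S)^{\varphi=\pi^m};
$$
see \cite{FF,KL,FS}. This scheme does not depend on $R^+$, and we also denote it by $X_R$. Analytification gives a morphism of sites $u\colon (X_S^{\ad})_{\et}\to (X_S)_{\et}$, and we put $\cF^{\ad}=u^*\cF$. The functor $S'\mapsto X_{S'}^{\ad}$ gives a morphism of sites $\tau\colon (X_S^{\ad})_{\et}\to S_{\et}$.

Throughout, $F$ and $C$ denote complete algebraically closed non-archimedean fields over $\mathbb F_q$, and $X=X_F$. The scheme $X$ is noetherian and regular of dimension one. Its closed points have algebraically closed residue fields, $H^0(X,\cO)=E$, and $\cO(x)\simeq\cO(1)$ for every closed point $x$. Every vector bundle on $X$ is a direct sum of the stable bundles $\cO(\lambda)$, $\lambda\in\Q$ \cite{FF}. So $X$ resembles a projective curve over an algebraically closed field, although its field of constants is $E$. We will see both aspects in its \'etale cohomology.

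\subsection{From local systems to constructible sheaves}
Fargues showed that $\Br(X)=0$, and that in degrees $\leq2$ the cohomology of a finite local system on $X$ is Galois cohomology of $E$ \cite[Thm.~3.7]{Fa}. Local Tate duality thereby becomes a Poincar\'e duality for local systems \cite[Cor.~3.8]{Fa}. For sheaves with ramification he proposed the following.

\begin{conjecture}[{\cite[Conj.~3.9 and 3.11]{Fa}}]\label{conj}
If $\cF$ is a constructible $\Z/n\Z$-module on $X$, then $H^i(X,\cF)\simeq H^i(X^{\ad},\cF^{\ad})$ for all $i$, and these groups vanish for $i\geq3$.
\end{conjecture}

The work closest to ours is that of Bartling \cite[Thm.~1.3]{Ba}, who proved the conjecture when $n$ is a prime different from $p$. For $n=p$ he obtained the vanishing on the adic side under a Stein hypothesis on Zariski open subsets. He also proved the comparison in degrees $\leq 2$ for constant coefficients on ramified coverings, at all primes.

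For coefficients prime to $p$, Verdier duality is available on the adic side, because the diamond $\Div^1$ is proper and cohomologically smooth \cite[Prop.~II.1.21]{FS}. Duality theories with $p$-torsion or $p$-adic coefficients in non-archimedean geometry are developed in \cite{LRZ,ALM}; we will not use them.

\subsection{The results}
We go beyond Conjecture \ref{conj} in two directions. The first is to allow any base. The scheme $X_S$ is then no longer noetherian in general.

\begin{theorem}\label{thmA}
Let $S$ be an affinoid perfectoid space over $\mathbb F_q$ and $\cF$ a torsion sheaf on $(X_S)_{\et}$.
\begin{enumerate}
\item[(a)] The map $R\Gamma(X_S,\cF)\to R\Gamma(X_S^{\ad},\cF^{\ad})$ is an isomorphism.
\item[(b)] The sheaves $R^i\tau_*\cF^{\ad}$ vanish for $i\geq3$, and their formation commutes with every map $S'\to S$ of affinoid perfectoid spaces. Their stalks are finite if $\cF$ is constructible.
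\end{enumerate}
In particular $\cd_\ell(X_S)\leq\cd_\ell(S)+2$ for every prime $\ell$.
\end{theorem}

The second direction is to determine the groups that do not vanish. For an integer $m\geq1$ put $|m|_E=[\cO_E:m\cO_E]^{-1}$.

\begin{theorem}\label{thmB}
Let $n\geq1$ be any integer, $\Lambda=\Z/n\Z$, and $\cF$ a constructible $\Lambda$-module on $X=X_F$.
\begin{enumerate}
\item[(a)] The groups $H^i(X,\cF)$ are finite, and zero for $i\geq3$. For every extension $C/F$ we have $H^i(X,\cF)\simeq H^i(X_C,\cF)$.
\item[(b)] For all $i$, the pairing
$$
H^i(X,\cF)\times\Ext_\Lambda^{2-i}(\cF,\mu_n)\longrightarrow H^2(X,\mu_n)\simeq\Lambda
$$
is perfect.
\item[(c)] If $m$ is the order of the geometric generic stalk of $\cF$, then
$$
\frac{\#H^0(X,\cF)\cdot\#H^2(X,\cF)}{\#H^1(X,\cF)}=|m|_E\prod_{x\ \mathrm{closed}}\frac{\#\cF_x}{m}.
$$
\item[(d)] For every open $U\subset X$ we have $R\Gamma(U,\cF)\simeq R\Gamma(U^{\ad},\cF^{\ad})$.
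\end{enumerate}
Moreover $\cd_\ell(X^{\ad})=2$ for every prime $\ell$, including $\ell=p$.
\end{theorem}

For a local system the product in (c) is $1$, and (c) is Tate's local Euler characteristic formula. The factors in the product are the local terms of the tame Grothendieck--Ogg--Shafarevich formula.

By a \emph{ramified covering} we mean the normalization $\nu\colon Y\to X$ of $X$ in a finite field extension of its function field. We write $E_Y=H^0(Y,\cO)$, and $e_y$ for the ramification index at a closed point $y$.

\begin{corollary}\label{corPic}
Let $Y\to X$ be a ramified covering of degree $d$, and put $r=\sum_y(e_y-1)$. The group $\Pic^0(Y)$ of line bundles of degree zero is divisible, and
$$
\Pic(Y)_{\mathrm{tors}}\simeq(\Q/\Z)^{r}\oplus(\Q_p/\Z_p)^{d[E:\Q_p]-[E_Y:\Q_p]}.
$$
\end{corollary}

\begin{remark}
Part (d) comes from purity on the adic curve (Proposition \ref{purity}), a problem raised in \cite[Remarque~3]{Ba}. In \cite[\S3.5]{Ba} it is asked whether an $\mathbb F_p$-sheaf on $X^{\ad}$ that is constructible in Huber's sense can have non-zero $H^3$. By the last assertion of Theorem \ref{thmB} it cannot, whether or not $F$ is spherically complete.
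\end{remark}

\begin{remark}
Finiteness and duality pass to higher dimension. Let $f\colon Z\to X$ be separated of finite type and $\cF$ constructible on $Z$. Then $Rf_*\cF$ and $Rf_!\cF$ have constructible cohomology \cite[Th.~finitude]{SGA}. Hence $H^i(Z,\cF)$ and $H^i(X,Rf_!\cF)$ are finite, and the latter is dual to $\Ext^{2-i}(\cF,Rf^!\mu_n)$. We do not treat the analogue of (d) in higher dimension.
\end{remark}

\subsubsection{The comparison}
Cover $X_S^{\ad}$ by two annuli. Algebraic functions are dense in the ring of functions on an annulus, so by the theorem of Fujiwara--Gabber an annulus has the cohomology of a pro-\'etale $X_S$-scheme. Over a field, the density is due to Fargues--Fontaine, and it is combined with henselization in \cite[\S3.5]{Ba}. We deduce that the adic cohomology is effaceable in degrees $\geq2$. What remains is to glue idempotents and torsors on finite $X_S$-schemes. These need not be flat, but the failure of flatness only contributes an ideal of square zero.

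\subsubsection{Finiteness and the Euler characteristic}
The mod $p$ cohomology of an affinoid is usually infinite, so we argue globally, by letting line bundles on a ramified covering move in families. The vanishing of an \'etale class is an open condition, while the triviality of a line bundle of degree zero is a closed one. Playing these against each other gives the finiteness of $\Pic(Y)[n]$ and the divisibility of $\Pic^0(Y)$. It also shows that Brauer classes survive extension of $F$, so a weak form of Tsen's theorem suffices to kill them. Duality then follows as for algebraic curves.

For (c) we prove a Lefschetz formula on the square of the diamond of points of $Y$. We conclude by Grothendieck's argument with projective modules \cite{Ra}. That a Chern class for the diagonal can replace local computations is an idea I take from the work of Zavyalov \cite{Za}.

\subsection{Overview of the contents}
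Section \ref{sec2} proves Theorem \ref{thmA}(a). Section \ref{sec3} studies Picard and Brauer groups of ramified coverings, and deduces Theorems \ref{thmB}(a) and \ref{thmA}(b). Section \ref{sec4} contains the remaining statements.

\section{Results on the comparison}\label{sec2}

\subsection{Recollections and a first reduction}
We write $\Lambda=\Z/n\Z$, and we often omit pullbacks of sheaves from the notation. For a compact interval $I=[a,b]\subset(0,\infty)$ with rational endpoints, let
$$
\cY_I=\{|\pi|^b\leq|[\varpi]|\leq|\pi|^a\}=\Spa(B_I,B_I^+)\subset\cY_S .
$$
The ring $B_I$ is a uniform Banach $E$-algebra, in which the Teichm\"uller lifts $[r]$, $r\in R$, span a dense subspace. If $b<qa$, then $\cY_I$ is an open subspace of $X_S^{\ad}$. We have $\cY_S^\lozenge=S\times\Spd E$. For all this see \cite[\S II.1]{FS}. We will use the following facts repeatedly.
\begin{enumerate}
\item[(Amp)] If $\cV$ is a vector bundle on $X_S^{\ad}$ and $m\gg0$, then $\cV(m)$ is generated by finitely many global sections and has no $H^1$. Vector bundles on $X_S$ and on $X_S^{\ad}$ are equivalent. This is due to Kedlaya--Liu; see \cite[Thm.~II.2.6, Prop.~II.2.7]{FS}.
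\item[(Lim)] \'Etale cohomology takes cofiltered limits of spatial diamonds to colimits \cite[Prop.~14.9]{ECD}.
\end{enumerate}
The cohomology of an \'etale sheaf on an analytic adic space over $\Z_p$ can be computed on its diamond, in the \'etale or in the v-topology \cite[14.7, 14.8, 15.6]{ECD}. None of these statements requires the torsion to be prime to $p$.

\begin{lemma}\label{affinoid}
Let $(B,B^+)$ be a complete Huber pair over $(E,\cO_E)$ and $\cF$ a torsion sheaf on $\Spec B$. Then $R\Gamma(\Spec B,\cF)\simeq R\Gamma(\Spd(B,B^+),\cF)$.
\end{lemma}

\begin{proof}
For a classical affinoid algebra with $B^+=B^\circ$, this is Hansen's extension \cite[Thm.~1.9]{Ha} of a theorem of Huber \cite[\S3.2]{Hu}. In general, for a finite subset $\Sigma\subset B^+$, let $B_\Sigma$ be the image of $E\langle T_\sigma:\sigma\in\Sigma\rangle\to B$, with the quotient topology. Then $B=\colim B_\Sigma$ and $B^+=\colim B_\Sigma^\circ$. If $(A,A^+)$ is perfectoid, an $E$-algebra map $B\to A$ sending $B^+$ into $A^+$ is automatically continuous. Hence $\Spd(B,B^+)=\lim\Spd(B_\Sigma,B_\Sigma^\circ)$. Both sides of the lemma commute with filtered colimits, so we may assume that $\cF$ is constructible. It then comes from some $B_\Sigma$, and we conclude by (Lim) and its analogue for schemes.
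\end{proof}

Fix a rational number $1<b<q$. The curve $X_S^{\ad}$ is covered by $U_1=\cY_{[1,b]}$ and $U_2=\cY_{[b,q]}$, whose intersection is $U_{12}\simeq\cY_{[1,1]}\sqcup\cY_{[b,b]}$. For $\alpha\in\{1,2,12\}$ put $B_\alpha=\cO(U_\alpha)$, and let $g_\alpha\colon\Spec B_\alpha\to X_S$ be the natural map. By Mayer--Vietoris and Lemma \ref{affinoid},
\begin{equation}\label{MV}
R\Gamma(X_S^{\ad},\cF^{\ad})\simeq\mathrm{fib}\bigl(R\Gamma(\Spec B_1,\cF)\oplus R\Gamma(\Spec B_2,\cF)\to R\Gamma(\Spec B_{12},\cF)\bigr).
\end{equation}
Theorem \ref{thmA}(a) has thus become a statement about schemes.

\subsection{Approximation by algebraic functions}

\begin{lemma}\label{dense}
Let $I=[a,b]$ with $b<qa$. There are $f_m\in P_m(R)$, $m\geq1$, invertible in $B_I$, such that the degree zero part $A$ of $P[f_1^{-1},f_2^{-1},\dots]$ has dense image in $B_I$.
\end{lemma}

\begin{proof}
For $x\in R$ topologically nilpotent put
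\begin{equation}\label{lambda}
\lambda_m(x)=\sum_{i\in\Z}\pi^{-mi}[x^{q^i}]\in P_m(R).
\end{equation}
Choose $c\in\Z[1/p]$ with $1/(q-1)<ca\leq cb<q/(q-1)$, and put $w_i=\pi^{-i}[\varpi^{c(q^i-1)}]$. At a rank one point of $\cY_I$ where $|[\varpi]|=|\pi|^\rho$, we have $|w_i|=|\pi|^{h(i)}$ with $h(i)=c\rho(q^i-1)-i$. The function $h$ is convex, vanishes at $0$, and is positive at $\pm1$. In view of its growth at $\pm\infty$, there is $\delta>0$ such that $h(i)\geq\delta(q^i+|i|)$ for all $i\neq0$ and $\rho\in I$.

Let $r\in R$, and choose $M\geq0$ with $|[r]|\leq|\pi|^{-M}$ on $\cY_I$. For large $m$ the element $r\varpi^{cm}$ is topologically nilpotent, and
$$
\lambda_m(r\varpi^{cm})/[\varpi^{cm}]=[r]+\sum_{i\neq0}[r^{q^i}]\,w_i^m .
$$
The last sum has spectral norm at most $|\pi|^{m\delta}$ as soon as $m\delta\geq M$. For $r=1$ this applies to all $m\geq1$. So $f_m=\lambda_m(\varpi^{cm})$ is invertible in $B_I$, and $\lambda_m(r\varpi^{cm})/f_m$ tends to $[r]$.
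\end{proof}

\begin{corollary}\label{acyclic}
If $\cI$ is an injective $\Lambda$-module on $(X_S)_{\et}$, then $H^j(\Spec B_\alpha,\cI)=0$ for $j>0$ and all $\alpha$.
\end{corollary}

\begin{proof}
It suffices to treat $B_I$ as in Lemma \ref{dense}. Let $A_0\subset A$ be the preimage of $B_I^\circ$. Then $A=A_0[1/\pi]$, and by density the $\pi$-adic completion of $A_0$ is $B_I^\circ$. Let $A_0^h$ be the henselization of $A_0$ along $\pi$. The theorem of Fujiwara--Gabber \cite[Cor.~1.18(2)]{BM} says that, for a ring henselian along a finitely generated ideal, completion does not change the cohomology of torsion sheaves on the complement of that ideal. Thus $H^j(\Spec B_I,\cI)=H^j(\Spec A_0^h[1/\pi],\cI)$. This is zero, because $\Spec A_0^h[1/\pi]$ is a cofiltered limit of affine schemes \'etale over $X_S$.
\end{proof}

\subsection{GAGA: finite schemes over the curve}
By Lemma \ref{dense} there are $t_1,t_2\in P_1(R)$ with $t_i$ invertible on $U_i$. The Koszul complex of $(t_1,t_2)$ and (Amp) give $P_{m+1}=t_1P_m+t_2P_m$ for $m\gg0$. So $X_S=D_+(t_1)\cup D_+(t_2)$ is quasi-compact and separated, and the maps $g_\alpha$ are affine.

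Put $\cB_\alpha=g_{\alpha*}\cO$. The sections of $\cB_\alpha$ on $D_+(t_i)$ are the colimit of the $H^0(U_\alpha,\cO(m))$ under multiplication by $t_i$. Since $H^1(X_S^{\ad},\cO(m))=0$ for $m\gg0$, we get an exact sequence of quasi-coherent sheaves
\begin{equation}\label{seq}
0\to\cO_{X_S}\to\cB_1\oplus\cB_2\to\cB_{12}\to0 .
\end{equation}
For an $X_S$-scheme $Z$ we write $Z_\alpha=Z\times_{X_S}\Spec B_\alpha$.

\begin{proposition}\label{glue}
\begin{enumerate}
\item[(a)] The maps $g_1,g_2$ are jointly surjective. Every closed point of $X_S$ is in the image of $X_C$ for some geometric point $\Spa(C,\cO_C)\to S$.
\item[(b)] Let $Z$ be finite over $X_S$. Locally constant functions on $Z_1$ and $Z_2$ that agree on $Z_{12}$ come from a unique locally constant function on $Z$.
\item[(c)] Let $Z$ be finite over $X_S$ and $G$ a finite group. Every pair of $G$-torsors on $Z_1$ and $Z_2$, together with an isomorphism over $Z_{12}$, comes from a $G$-torsor on $Z$.
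\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cM$ be a quasi-coherent $\cO_{X_S}$-algebra and $\cM_\alpha=\cM\otimes\cB_\alpha$. By \eqref{seq} there is an exact sequence of $\cM$-modules
$$
\mathcal{T}or_1(\cM,\cB_{12})\to\cM\to\cM_1\times_{\cM_{12}}\cM_2\to0 .
$$
Let $J\subset\cM$ be the image of the first map. The Tor sheaf is a module over $\cM_{12}$, and $J$ maps to zero in $\cM_{12}$. Hence $J^2=0$.

(a) Taking for $\cM$ the direct image of a residue field of $X_S$, we see that $\cM_1$ and $\cM_2$ are not both zero. This gives surjectivity. A closed point is therefore the image of a maximal ideal of $B_1$ or $B_2$, and this ideal is the support of a rank one point of $X_S^{\ad}$. As $\cY_S^\lozenge=S\times\Spd E$, that point comes from some $X_C^{\ad}$.

(b) Take for $\cM$ the algebra of $Z$. Idempotents lift uniquely along $\cM\to\cM/J$.

(c) Write the torsors as $W_\alpha=\Spec C_\alpha\to Z_\alpha$. Choose surjections of modules $s_i\colon B_i^{k_i}\to C_i$ for $i=1,2$. Over $B_{12}$ there are matrices $v,w$ with $s_1v=s_2$ and $s_2w=s_1$, so that
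$$
(s_1,0)\begin{pmatrix}1&v\\0&1\end{pmatrix}=(s_1,s_2)=(0,s_2)\begin{pmatrix}1&0\\w&1\end{pmatrix}.
$$
We can therefore glue the free modules of rank $k_1+k_2$ on $U_1$ and $U_2$ to a vector bundle $\cV$ on $X_S^{\ad}$ with compatible surjections $\cV(U_\alpha)\to C_\alpha$. By (Amp), $\cV$ is a quotient of some $\cO(-m)^k$. This gives a map from $\cO_{X_S}(-m)^k$ to the quasi-coherent algebra
$$
\cC=g_{1*}C_1\times_{g_{12*}C_{12}}g_{2*}C_2,
$$
and shows that $g_i^*\cC\to C_i$ is surjective for $i=1,2$.

Let $W=\Spec\cC$ and $\bar Z=\Spec(\cM/J)$. We have $\cC^G=\cM/J$, so $\bar Z=W/G$, and $G$ acts transitively on the geometric fibres of $W\to\bar Z$. By (a), after enlarging its field, a geometric point of $\bar Z$ comes from some $Z_i$. Since $W_i\to W\times_{\bar Z}Z_i$ is a closed immersion, the fibre over this point has at least $\#G$ elements. So $G$ acts freely on the geometric points of $W$. This implies that $W\to W/G$ is a $G$-torsor, with no noetherian hypothesis \cite[Thm.~1.3]{CHR}. The equivariant maps $W_\alpha\to W\times_{\bar Z}Z_\alpha$ are then compatible isomorphisms. Finally, $W$ extends to $Z$ because $J^2=0$.
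\end{proof}

\subsection{Proof of Theorem \ref{thmA}(a)}
Put $\Psi^i(\cF)=H^i(X_S^{\ad},\cF^{\ad})$. Both $\Psi^i$ and $H^i(X_S,-)$ commute with filtered colimits, so we may work with $\Lambda$-modules.

A constructible $\Lambda$-module embeds into a finite sum $\cG$ of sheaves $f_*M$, where $f\colon Z\to X_S$ is finite and finitely presented and $M$ is a finite $\Lambda$-module \cite[Tag 09Z7]{St}. By \eqref{MV} and Proposition \ref{glue}, the map $H^i(X_S,\cG)\to\Psi^i(\cG)$ is bijective for $i=0$ and surjective for $i=1$. By left exactness and passage to colimits, $H^0(X_S,-)=\Psi^0$ on all $\Lambda$-modules.

Let $\cI$ be injective. By \eqref{MV} and Corollary \ref{acyclic}, $\Psi^i(\cI)=0$ for $i\geq2$. A class in $\Psi^1(\cI)$ comes from a constructible sheaf $\cF$ mapping to $\cI$. The map $\cF\to\cI$ extends to a sheaf $\cG\supset\cF$ as above, so the class comes from $H^1(X_S,\cI)=0$. Hence the $\Psi^i$ are the derived functors of $H^0(X_S,-)$. \qed

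\section{Results on finiteness and vanishing}\label{sec3}

Let $K$ be the function field of $X=X_F$. Let $\nu\colon Y\to X$ be a ramified covering of degree $d$, with function field $L$. Since we are in characteristic zero, $\nu$ is finite, flat and generically \'etale. For $S$ over $F$ put $Y_S=Y\times_XX_S$. The degree of a divisor on $Y$ is the sum of its multiplicities. Most of this section is devoted to the following statement.

\begin{proposition}\label{key}
\begin{enumerate}
\item[(a)] The group $H^1(Y,\mu_n)$ is finite, and $H^1(Y,\mu_n)\simeq H^1(Y_C,\mu_n)$ for every extension $C/F$.
\item[(b)] The group $\Pic^0(Y)$ is divisible.
\item[(c)] We have $\Br(L)=0$.
\end{enumerate}
\end{proposition}

\subsection{Preparations on families}
Consider a condition on geometric points $\Spa(C,C^+)\to S$ which depends only on the map $R\to C$ and is insensitive to enlarging $C$. It defines a subset of $|S|$, its \emph{locus}, which is stable under specialization and generization.

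Theorem \ref{thmA}(a) and (Lim) show that $S'\mapsto H^i(X_{S'},\cF)$ takes cofiltered limits of affinoid perfectoid spaces to colimits, for any torsion sheaf $\cF$. We call this property \emph{continuity}. By finite pushforward, it holds for the $Y_{S'}$ as well, and so does the next lemma.

\begin{lemma}\label{open}
\begin{enumerate}
\item[(a)] For an extension $C'/C$, the space $\Spa(C',\cO_{C'})$ is a cofiltered limit of connected affinoid perfectoid spaces over $C$, each having a $C$-point.
\item[(b)] For a torsion sheaf $\cF$ on $X_C$, the map $H^i(X_C,\cF)\to H^i(X_{C'},\cF)$ is injective.
\item[(c)] For a torsion sheaf $\cF$ on $X_S$ and $\alpha\in H^i(X_S,\cF)$, the locus where $\alpha_C=0$ is open in $|S|$.
\end{enumerate}
\end{lemma}

\begin{proof}
A finite subset $\Sigma\subset\cO_{C'}$ defines a point of the perfectoid ball $\Spa C\langle T_\sigma^{1/p^\infty}:\sigma\in\Sigma\rangle$. Consider the connected rational neighbourhoods of these points, for all $\Sigma$. They are perfections of non-empty rigid affinoids, so they have $C$-points. The colimit of their rings $\cO^+/\varpi$ maps onto $\cO_{C'}/\varpi$. The map is injective because $|f|\leq|\varpi|$ is a rational condition. This proves (a), and (b) follows by continuity.

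By (b), the locus in (c) is well defined. Above each point of $S$ there is a geometric point which is the limit of its affinoid \'etale neighbourhoods. If $\alpha$ vanishes there, it vanishes on one of these neighbourhoods, whose image is open.
\end{proof}

We now turn to line bundles. Put $\cA=\nu_*\cO_Y$.

\begin{lemma}\label{closed}
\begin{enumerate}
\item[(a)] The ring $E_Y$ is a finite field extension of $E$. For every $C/F$, the scheme $Y_C$ is a ramified covering of $X_C$, and $H^0(Y_C,\cO)=E_Y$.
\item[(b)] A line bundle on $Y_C$ of degree at least $-\deg\cA$ has a non-zero section.
\item[(c)] The map $\Pic(Y)\to\Pic(Y_C)$ is injective.
\item[(d)] Let $\cL$ be a line bundle on $Y_S$ of degree zero on each geometric fibre. The locus $Z\subset|S|$ where $\cL_C$ is trivial is closed. There is an affinoid perfectoid $S'\to S$ with image $Z$ such that $\cL$ is trivial on $Y_{S'}$.
\end{enumerate}
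\end{lemma}

\begin{proof}
(a) The ring $E_Y$ is a domain, and each of its elements satisfies its characteristic polynomial, of degree $d$ over $E$. So it is a finite extension of $E$. A bundle of positive slope has an infinite-dimensional space of sections. Hence $\cA$ is the sum of a non-zero trivial bundle and of bundles $\cO(\lambda)$ with $\lambda<0$. This decomposition persists over $C$, so $H^0(Y_C,\cO)=E_Y$ and $Y_C$ is connected.

A closed point $x\in X$ is the divisor of an element of $P_1(F)$, so its preimage in $X_C$ is a single reduced closed point. If $t$ is a uniformizer at $x$, then
\begin{equation}\label{local}
\cA\otimes\widehat\cO_{X,x}\simeq\prod_{y\mapsto x}\widehat\cO_{X,x}[t^{1/e_y}].
\end{equation}
Thus $Y_C$ is regular above the branch points. Elsewhere it is \'etale over $X_C$.

(b) We have $\deg\nu_*\cL=\deg\cL+\deg\cA$, and a vector bundle of non-negative degree has a slope $\geq0$, hence a non-zero section.

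(c) A line bundle $\cL$ of degree zero is trivial if and only if it has a non-zero section, that is, if and only if the largest slope of $\nu_*\cL$ is $\geq0$. Degrees and slopes do not change under extension of $F$.

(d) The Harder--Narasimhan polygon of a vector bundle on $X_S$ is upper semicontinuous. If it is constant, the bundle is pro-\'etale locally on $S$ a sum of bundles $\cO(\lambda)$. These are results of Kedlaya--Liu; see \cite[Thm.~II.2.19]{FS}. The first, with the criterion in (c), shows that $Z$ is closed.

The preimage of $Z$ in a totally disconnected cover of $S$ is closed and stable under generization, so it is an affinoid perfectoid space $S'$ \cite[Lemma~7.6]{ECD}. Over $S'$, the bundle $\nu_*\cL$ has everywhere the polygon of $\cA$. After replacing $S'$ by a cover, it therefore has a direct summand $\cO$. We get a section of $\cL$ which is non-zero on each $Y_C$, and hence has no zero there. By Proposition \ref{glue}(a) its zero locus contains no closed point of the quasi-compact scheme $Y_{S'}$, so it is empty.
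\end{proof}

\subsection{The diamond of points of a covering}\label{secD}
Recall the sheaf $\Div^1=\Spd E/\varphi^\Z$. Let $T=\Spa(R,R^+)$ be totally disconnected over $F$. A point of $\Div^1(T)$ comes from an untilt $R^\sharp$ over $E$. By \cite[Prop.~II.1.18]{FS} and (Amp), it defines an effective Cartier divisor $\Spec R^\sharp\subset X_T$, compatibly with base change in $T$.

Let $D(T)$ be the set of such points together with a lift $a\colon\Spec R^\sharp\to Y_T$. This defines a v-sheaf $D$ over $\Spd F\times\Div^1$. Its pullback to $\Spd F\times\Spd E=\cY_F^\lozenge$ is the diamond of the finite covering $\widetilde Y=Y^{\ad}\times_{X^{\ad}}\cY_F$ of $\cY_F$. Since $\Div^1$ is proper and representable in spatial diamonds \cite[Prop.~II.1.21]{FS}, $D$ is a spatial diamond, separated over $F$. The set $D(C,C^+)$ is the set of closed points of $Y_C$. From now on, products of diamonds are taken over $F$.

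The rings $R^\sharp$ form a sheaf $\cO^\sharp$ on $D_v$. For $S$ affinoid perfectoid over $F$, the maps $a$ define a morphism of ringed topoi
$$
\varepsilon\colon((D\times S)_v,\cO^\sharp)\to((Y_S)_{\et},\cO).
$$
In particular $\varepsilon^*$ is compatible with the Chern classes defined by the Kummer sequences.

\begin{lemma}\label{points}
\begin{enumerate}
\item[(a)] There is an equivalence $D_{\et}\simeq Y^{\ad}_{\et}$. For every torsion sheaf $\cF$ on $Y_S$, the map $\varepsilon^*\colon R\Gamma(Y_S,\cF)\to R\Gamma(D\times S,\cF)$ is an isomorphism. In particular $D$ is connected.
\item[(b)] For $b\in D(T)$, the ideal $I_b$ of the closed immersion $b\colon\Spec R^\sharp\to Y_T$ is invertible, and its formation commutes with base change in $T$.
\end{enumerate}
\end{lemma}

We write $\cO(b)=I_b^{-1}$.

\begin{proof}
(a) The diamonds $D\times S$ and $Y^{\ad,\lozenge}\times_{X^{\ad,\lozenge}}X_S^{\ad,\lozenge}$ are the quotients of $\widetilde Y^\lozenge\times S$ by the two partial Frobenii. The composite of these is the absolute Frobenius, which acts trivially on the \'etale site. So the two quotients have the same \'etale site, and the two pullbacks of $\cF$ correspond. Finite pushforward is exact and commutes with analytification, as one sees on stalks. It remains to apply Theorem \ref{thmA}(a) to $\nu_*\cF$.

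(b) The sheaf $\nu_*I_b$ is the kernel of a surjection from the vector bundle $\cA_T$ onto the structure sheaf of a Cartier divisor, which remains Cartier after base change in $T$. So it is a vector bundle of rank $d$, and it commutes with base change. On each $Y_C$ the ideal is invertible, because $Y_C$ is regular.

Let $x\in X_T$ be a closed point. By Proposition \ref{glue}(a) and descent along a field extension, $\nu_*I_b\otimes\kappa(x)$ is invertible, hence free, over the artinian ring $\cA_T\otimes\kappa(x)$. A lift of a generator gives an isomorphism $\cA_T\simeq\nu_*I_b$ near $x$. These neighbourhoods cover $X_T$.
\end{proof}

\subsection{The Picard group}
Choose a totally disconnected $T$ with a surjection $b\colon T\to D$, a closed point $y_0\in Y$, and an integer $N\geq\max(1,-\deg\cA)$. Put $Q=T^N$, and consider on $Y_Q$ the line bundle
$$
\cP=\cO(b_1)\otimes\dots\otimes\cO(b_N)\otimes\cO(-Ny_0).
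$$
By Lemma \ref{closed}(b), every line bundle of degree zero on $Y_C$ becomes a geometric fibre of $\cP$ after enlarging $C$.

\begin{proof}[Proof of Proposition \ref{key}(a)]
For every $C/F$ we have the Kummer sequence
\begin{equation}\label{kummer}
0\to E_Y^\times/n\to H^1(Y_C,\mu_n)\to\Pic(Y_C)[n]\to0 .
\end{equation}
Let $\alpha\in H^1(Y_S,\mu_n)$. The locus where the associated line bundle is trivial is closed, by Lemma \ref{closed}(d). It is the disjoint union of the loci $\{\alpha=e\}$ for $e\in E_Y^\times/n$, and these are open by Lemma \ref{open}(c). Hence the locus $\{\alpha=0\}$ is open and closed.

Now take a class in $H^1(Y_C,\mu_n)$. By Lemma \ref{open}(a) and continuity, it comes from a class $\alpha$ over a connected $S$ with an $F$-point. Let $\beta\in H^1(Y,\mu_n)$ be the value of $\alpha$ at that point. The locus where $\alpha-\beta$ vanishes is non-empty, open and closed, so $\alpha_C=\beta_C$. Together with Lemma \ref{open}(b), this gives $H^1(Y,\mu_n)\simeq H^1(Y_C,\mu_n)$.

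For finiteness, apply Lemma \ref{closed}(d) to $\cP^n$. We get an affinoid $S'\to Q$, whose image is the locus where $\cP^n$ is trivial, and a trivialization of $\cP^n$ on $Y_{S'}$. This defines a class $\alpha\in H^1(Y_{S'},\mu_n)$. By the previous paragraph, the open loci $\{\alpha=\beta\}$, $\beta\in H^1(Y,\mu_n)$, cover $S'$. As $S'$ is quasi-compact, finitely many of them do. Every element of $\Pic(Y)[n]$ occurs as a geometric fibre of $\cP$ over $S'$. So $\Pic(Y)[n]$ is finite by Lemma \ref{closed}(c), and we conclude by \eqref{kummer}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}(b)]
Let $W\subset|T|$ be the locus where the class $c_1(\cO(b-y_0))\in H^2(Y_T,\mu_n)$ vanishes. It is open. The class vanishes at a geometric point exactly when $\cO(b-y_0)$ is an $n$-th power there, and an $n$-th root has degree zero. So $W$ is the image of the closed subset of $|T\times Q|$ where $\cO(b-y_0)\otimes\cP^{-n}$ is trivial. It follows that $W$ is pro-constructible. Being stable under specialization, it is closed.

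By its definition, $W$ is the preimage of a subset of $|D|$ containing $y_0$. Since $|T|\to|D|$ is a quotient map and $D$ is connected, $W=|T|$. By Lemma \ref{open}(b), $\cO(y-y_0)$ is an $n$-th power in $\Pic^0(Y)$ for every closed point $y\in Y$. These bundles generate $\Pic^0(Y)$.
\end{proof}

\subsection{The Brauer group}
Fargues conjectured in \cite{Fa} that $K$ has the property $(C_1)$. We only need the following weaker statement, in which the base field may grow. The count of parameters is that of Tsen.

\begin{lemma}\label{tsen}
Let $\Phi$ be a form of degree $e\geq1$ in $r>e$ variables over $K$. There is an extension $C/F$ such that $\Phi$ has a non-trivial zero in the function field of $X_C$.
\end{lemma}

\begin{proof}
Let $F_0\subset F$ be the completed algebraic closure of $\mathbb F_q(\!(\varpi)\!)$. Its value group is countable, so after enlarging $F$ there is $\rho\in|F^\times|\smallsetminus|F_0^\times|$ with $\rho<1$. We may assume that the coefficients of $\Phi$ lie in $P_c(F)$ for some $c$. Choose $m$ such that $k=rm$ is greater than $s=em+c+1$.

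Take $t_1,t_2\in P_1(F_0)$ without common zero. The monomials of degree $m-1$ in $t_1,t_2$ give an exact sequence
$$
0\to\cO^{m-1}\to\cO(1)^m\to\cO(m)\to0,
$$
pulled back from $\mathbb P^1_E$. So the kernel of $P_1(C)^m\to P_m(C)$ is independent of $C\supset F_0$. The map $\lambda_1\colon\mathfrak m_C\to P_1(C)$ of \eqref{lambda} is bijective \cite[Prop.~II.2.2]{FS}. Combining $r$ copies of these maps, we get a map
$$
v\colon\mathfrak m_C^{k}\to P_m(C)^r
$$
with $v(0)=0$, all of whose zeros have coordinates in $F_0$. It suffices to find $C$ and $z\in\mathfrak m_C^k$ with $\max|z_j|=\rho$ and $\Phi(v(z))=0$.

Let $R$ be the ring of functions on the perfectoid closed ball of radius $\rho$ over $F$, with coordinates $T_1,\dots,T_k$. Let $\Omega$ be the compact subset $\{\max|T_j|=\rho\}$ of its Berkovich spectrum. The same formulas define $\sigma=\Phi(v(T))\in P_{em+c}(R)$. Choose $s$ distinct closed points of $X$. They give untilts $R_1^\sharp,\dots,R_s^\sharp$ of $R$, and $\sigma$ has values $h_i\in R_i^\sharp$. By tilting, the $|h_i|$ are continuous functions on the Berkovich spectrum of $R$, and they vanish at the origin. A section of $\cO(em+c)$ with $s$ zeros is zero, so it is enough to find a common zero of the $h_i$ in $\Omega$. By compactness, it is enough to find for arbitrarily small $\epsilon>0$ a point of $\Omega$ where all $|h_i|\leq\epsilon$.

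Scholze's approximation lemma \cite[Cor.~6.7(i)]{Sc} gives, for arbitrarily small $\epsilon$, elements $h_i'\in R$ with $\max(|h_i|,\epsilon)=\max(|h_i'|,\epsilon)$ everywhere. This property survives changing $h_i'$ by an element of norm $\leq\epsilon$. So we may assume that $h_i'\in F[T_1^{1/p^\infty},\dots,T_k^{1/p^\infty}]$ and $h_i'(0)=0$. Suitable $p$-power powers of the $h_i'$ are polynomials. Since $s<k$, their common zero locus in $\mathbb A^k_F$ contains an irreducible closed curve through the origin. The Berkovich space of this curve is connected \cite[Thm.~3.4.8]{Be}, and $\max|T_j|$ is unbounded on it. So it meets $\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}(c)]
The residue fields of $Y$ at closed points are algebraically closed, so the residue sequence \cite[Prop.~2.1]{Gr} gives $H^2(Y,\mathbb G_m)=\Br(L)$. Thus we have an exact sequence
\begin{equation}\label{kummer2}
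0\to\Pic(Y)/n\to H^2(Y,\mu_n)\to\Br(L)[n]\to0 .
\end{equation}
By part (b), applied over $F$ and over $C$, the degree identifies both $\Pic(Y)/n$ and $\Pic(Y_C)/n$ with $\Lambda$. Lemma \ref{open}(b) then shows that $\Br(L)\to\Br(L_C)$ is injective, where $L_C$ is the function field of $Y_C$.

Suppose that (c) fails. Among all $F$ and $L$, choose a central division algebra $H$ over $L$ of minimal degree $m>1$. The form $\mathrm N_{L/K}\circ\mathrm{Nrd}$ on $H$ has degree $md$ in $m^2d$ variables over $K$. By Lemma \ref{tsen}, $H\otimes_LL_C$ is not a division algebra for some $C$. By minimality it is split, which contradicts the injectivity.
\end{proof}

By \eqref{kummer2}, we now have an isomorphism
$$
\textstyle\int\colon H^2(Y,\mu_n)\xrightarrow{\ \sim\ }\Lambda,\qquad \int c_1(\cL)=\deg\cL .
$$

\subsection{Proof of Theorems \ref{thmB}(a) and \ref{thmA}(b)}\label{secfin}
Proposition \ref{key}(c) implies $\cd(K)\leq1$ \cite[II.3.1]{Se1}. Let $U\subset X$ be a non-empty open subset, $\eta\colon\Spec K\to U$ its generic point, and $\cF$ a torsion sheaf on $U$. The cone of $\cF\to R\eta_*\eta^*\cF$ has cohomology sheaves in degrees $\leq1$, and their generic stalks are zero. Such sheaves are sums of skyscrapers at points with algebraically closed residue field, so they are acyclic. Hence
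\begin{equation}\label{van}
H^i(U,\cF)=0\quad\text{for } i\geq3 .
\end{equation}

Call a sheaf \emph{elementary} if it is a finite sum of skyscrapers $i_{x*}\Lambda$ and of sheaves $\nu_*\Lambda$, where $E_Y$ contains the $n$-th roots of unity. As in \cite[Lemme~2.1]{Ba}, a constructible $\Lambda$-module $\cF$ embeds into an elementary sheaf. Indeed, choose $Y$ on which $\cF$ is generically constant, with stalk $M$. The map $\cF\to\nu_*M$ is injective away from finitely many points; one adds the stalks at these points, and embeds the finite modules into free ones.

By Lemma \ref{closed}(a), Proposition \ref{key} and \eqref{van}, the cohomology of an elementary sheaf is finite and invariant under extension of $F$. A right resolution by elementary sheaves now gives Theorem \ref{thmB}(a). By passage to colimits, the invariance holds for all torsion sheaves.

Finally let $S$ be arbitrary. By continuity, the stalk of $R^i\tau_*\cF^{\ad}$ at $s\in S$ is $H^i(X_C,\cF)$, where $C$ is the completed algebraic closure of the completed residue field at $s$. So Theorem \ref{thmA}(b) follows from what we have just proved. The bound on $\cd_\ell(X_S)$ follows from Theorem \ref{thmA}(a) and the Leray spectral sequence for $\tau$. \qed

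\section{Results on duality and the Euler characteristic}\label{sec4}

\subsection{Proof of Theorem \ref{thmB}(b)}
We follow the classical argument for curves. Write $(-)^\vee$ for the exact functor $\Hom_\Lambda(-,\Lambda)$. The pairing defines a map
$$
\delta_\cF\colon R\Gamma(X,\cF)\to R\Hom(\cF,\mu_n)^\vee[-2],
$$
and we write $\delta^i_\cF$ for the induced map on $H^i$. For $\cF=i_{x*}\Lambda$ it is an isomorphism, since $R\Gamma_x(X,\mu_n)=\Lambda[-2]$ is generated by the class of $x$, which has degree one.

Next let $\cF=\nu_*\Lambda$ be elementary. If $j$ is the inclusion of a dense open subset of a regular scheme of dimension one on which $n$ is invertible, and $\cL$ is a local system, then $R\mathcal Hom(j_*\cL,\mu_n)=j_*\mathcal Hom(\cL,\mu_n)$ \cite[Dualit\'e, Thm.~1.3]{SGA}. So the norm $\nu_*\mu_n\to\mu_n$ identifies $R\mathcal Hom(\nu_*\Lambda,\mu_n)$ with $\nu_*\mu_n$. The norm of line bundles preserves degrees. Hence our pairing is the cup product
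$$
H^i(Y,\Lambda)\times H^{2-i}(Y,\mu_n)\to H^2(Y,\mu_n)\simeq\Lambda .
$$
As $\mu_n\simeq\Lambda$ on $Y$, the maps $\delta^0_\cF$ and $\delta^2_\cF$ are bijective. It follows that $\delta^0$ is injective for every constructible sheaf, since such a sheaf embeds into an elementary one.

Let $a\in H^1(Y,\Lambda)$ be in the kernel of $\delta^1_\cF$. It dies on a connected finite \'etale cover of $Y$. So there is an exact sequence $0\to\cF\to\cG\to\mathcal Q\to0$, with $\cG$ elementary, such that $a$ is the boundary of some $c\in H^0(X,\mathcal Q)$. Then $\delta^0_{\mathcal Q}(c)$ comes from $\Ext^2(\cG,\mu_n)^\vee$. Since $\delta^0_\cG$ is surjective and $\delta^0_{\mathcal Q}$ is injective, $c$ comes from $H^0(X,\cG)$, and $a=0$. Thus $\delta^1_\cF$ is an injection between finite groups of the same order. This proves the theorem for elementary sheaves.

For general $\cF$, let $\mathcal K(\cF)$ be the cone of $\delta_\cF$. We have $\Ext^i(\cF,\mu_n)=0$ for $i\geq3$. Indeed, this holds for sheaves $j_!\cL$ by \eqref{van}, and for skyscrapers because $R\Hom(i_{x*}M,\mu_n)=M^\vee[-2]$. So $\mathcal K(\cF)$ lies in degrees $\geq-1$ for all constructible $\cF$. If $\cF\subset\cG$ with $\cG$ elementary, then $\mathcal K(\cF)\simeq\mathcal K(\cG/\cF)[-1]$. By induction $\mathcal K(\cF)$ lies in degrees $\geq k$ for every $k$, so it is zero. \qed

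\subsection{The class of the diagonal}
We first record a standard consequence of \S\ref{secfin}. The functor $R\Gamma(X,-)$ has finite cohomological dimension on torsion sheaves and commutes with direct sums. So if $A$ is a finite ring and $\cG$ a constructible sheaf of $A$-modules with projective stalks, then
\begin{equation}\label{proj}
R\Gamma(X,\cG)\otimes_A^LM\simeq R\Gamma(X,\cG\otimes_AM)
\end{equation}
for every $A$-module $M$. Thus $R\Gamma(X,\cG)$ has finite Tor-dimension and finite cohomology, so it is a perfect complex.

Let $D$ be the diamond of \S\ref{secD}. On $D\times D$ put $\mu=\pr_1^*\mu_n$. The natural map from the constant complex $R\Gamma(Y,\mu_n)$ on $D_{\et}$ to $R\pr_{2*}\mu$ is an isomorphism. Indeed, by (Lim) and Lemma \ref{points}(a), its stalks are the maps $R\Gamma(Y,\mu_n)\to R\Gamma(Y_C,\mu_n)$, to which Theorem \ref{thmB}(a) applies. As $R\Gamma(Y,\mu_n)$ is perfect, we obtain the K\"unneth formula
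\begin{equation}\label{kunneth}
R\Gamma(Y,\mu_n)\otimes^L_\Lambda R\Gamma(Y,\Lambda)\simeq R\Gamma(D\times D,\mu).
\end{equation}
We also obtain from $\int$ a morphism $R\pr_{2*}\mu\to\Lambda[-2]$. For $Z\subset|D|$ closed, it induces maps
$$
\Tr\colon H^{i+2}_{D\times Z}(D\times D,\mu)\to H^i_Z(D,\Lambda),
$$
which are linear for cup product with classes pulled back by $\pr_2$. For $\beta\in H^i(D,\mu_n)$ we have $\Tr(\pr_1^*\beta)=\int\beta$, with the convention that $\int\beta=0$ if $i\neq2$.

By Lemma \ref{points}(b), the rule $(a,b)\mapsto a^*\cO(b)$ defines an invertible $\pr_1^*\cO^\sharp$-module on $(D\times D)_v$. Its canonical section vanishes at a geometric point exactly when $a=b$, so it is a trivialization outside the closed diagonal $\Delta$. The Kummer sequence for $\pr_1^*\cO^\sharp$ gives a class
$$
[\Delta]\in H^2_\Delta(D\times D,\mu).
$$

\begin{lemma}\label{diag}
\begin{enumerate}
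\item[(a)] We have $\Tr[\Delta]=1$ in $H^0(D,\Lambda)$.
\item[(b)] For $Z\subset|D|$ closed and $\alpha\in H^i_Z(D,\Lambda)$, we have $\pr_1^*\alpha\cup[\Delta]=\pr_2^*\alpha\cup[\Delta]$ in $H^{i+2}_{\Delta(Z)}(D\times D,\mu)$. Consequently $\Tr(\pr_1^*\alpha\cup[\Delta])=\alpha$.
\item[(c)] Let $g\neq1$ be an automorphism of $Y$ over $X$. Its fixed scheme $Y^g$ is a reduced divisor, and $\int(1,g)^*[\Delta]=\#Y^g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The restriction of $[\Delta]$ to $D\times\{y_0\}$ is $c_1(\cO(y_0))$, and $D$ is connected.

(b) View $[\Delta]$ as a morphism $\Delta_*\Lambda\to\mu[2]$, and $\alpha$ as a morphism $\Lambda_Z\to\Lambda[i]$. For $k=1,2$, the product $\pr_k^*\alpha\cup[\Delta]$ is the composite of $[\Delta]$ with
$$
\pr_k^*\alpha\otimes\Delta_*\Lambda=\Delta_*\Delta^*\pr_k^*\alpha=\Delta_*\alpha .
$$
This does not depend on $k$. The second assertion follows from (a) and the linearity of $\Tr$.

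(c) At a fixed point $y$, the automorphism $g$ multiplies the uniformizer $t^{1/e_y}$ of \eqref{local} by a root of unity different from $1$. So $Y^g$ is a reduced divisor.

Let $a\in D(T)$ and $b=ga$. They lie over the same divisor $\Spec R^\sharp\subset X_T$, so both factor through the closed subscheme $Y\times_X\Spec R^\sharp$ of $Y_T$. Let $J$ be the ideal of the diagonal in $Y\times_XY$. This diagonal is flat over the second factor, so the ideal of $b$ in $Y\times_X\Spec R^\sharp$ is $(1\times b)^*J$. We get surjections, functorial in $T$,
$$
a^*I_b\twoheadrightarrow a^*(1\times b)^*J=a^*(1,g)^*J\twoheadrightarrow a^*\cO(-Y^g).
$$
Both ends are invertible $R^\sharp$-modules, so the composite is an isomorphism. Hence $(1,g)^*[\Delta]=c_1(\cO(Y^g))$ in $H^2(D,\mu_n)$.
\end{proof}

\subsection{The trace formula and the Euler characteristic}
Let $\ell$ be any prime. We define $\ell$-adic cohomology by passing to the limit over $n=\ell^k$. All groups at finite level are finite, so no higher limits occur.

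\begin{proposition}\label{lefschetz}
For every automorphism $g\neq1$ of $Y$ over $X$,
$$
\sum_i(-1)^i\tr\bigl(g^*\mid H^i(Y,\Q_\ell)\bigr)=\#Y^g .
$$
\end{proposition}

\begin{proof}
Let $(v_j)$ be a homogeneous basis of $H^*(Y,\Q_\ell)$, with $v_j$ of degree $d_j$. The complexes in \eqref{kunneth} are perfect and compatible with change of $n$. Passing to the limit, we can write
$$
[\Delta]=\sum_j\pr_1^*w_j\cup\pr_2^*v_j,\qquad w_j\in H^{2-d_j}(Y,\Q_\ell(1)).
$$
Lemma \ref{diag}(b) gives $v_k=\sum_j(\int v_k\cup w_j)\,v_j$, so $\int v_k\cup w_j=\delta_{jk}$. By Lemma \ref{diag}(c),
$$
\#Y^g=\sum_j\int w_j\cup g^*v_j=\sum_j(-1)^{d_j}\int g^*v_j\cup w_j .
$$
The last integrals are the diagonal entries of the matrix of $g^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}(c)]
Both sides are multiplicative in short exact sequences, and they agree for skyscrapers. They also agree for $\mu_\ell$. Indeed its cohomology groups are $\mu_\ell(E)$, $E^\times/\ell$ and $\Z/\ell\Z$, and
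\begin{equation}\label{units}
\#(E^\times/\ell)=\ell\cdot\#\mu_\ell(E)\cdot|\ell|_E^{-1}.
\end{equation}
Write $\chi$ for the alternating sum of the $\mathbb F_\ell$-dimensions of the cohomology groups. By d\'evissage it suffices to prove
\begin{equation}\label{rank}
\chi(X,j_!\cL)=\mathrm{rk}(\cL)\cdot\chi(X,j_!\mu_\ell)
\end{equation}
for an $\mathbb F_\ell$-local system $\cL$ on a non-empty open subset $j\colon U\to X$.

Choose a connected finite \'etale Galois cover $V\to U$, with group $G$, which trivializes $\cL$ and $\mu_\ell$. Let $\nu\colon Y\to X$ be the corresponding ramified covering. The sheaves $\cG_k=j_!j^*\nu_*(\Z/\ell^k\Z)$ have free stalks over $\Z/\ell^k\Z[G]$. By \eqref{proj}, the $R\Gamma(X,\cG_k)$ form a compatible system of perfect complexes. Their limit $\mathcal K$ is a perfect complex of $\Z_\ell[G]$-modules, and
$$
R\Gamma(X,j_!\cL)\simeq\mathcal K\otimes^L_{\Z_\ell[G]}M,
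$$
where $M$ is the representation of $G$ attached to $\cL$.

The character of $\mathcal K[1/\ell]$ is that of $H^*(Y,\Q_\ell)$ minus the permutation character of $Y\smallsetminus V$. An element $g\neq1$ has no fixed point in $V$, so this character vanishes at $g$ by Proposition \ref{lefschetz}. Finitely generated projective $\Z_\ell[G]$-modules are determined by their characters \cite[\S16.1]{Se2}. Therefore $\#G\cdot[\mathcal K]=c\cdot[\Z_\ell[G]]$ in $K_0(\Z_\ell[G])$ for some integer $c$, and
$$
\#G\cdot\chi(X,j_!\cL)=c\cdot\mathrm{rk}(\cL).
$$
The same holds for $\mu_\ell$, with the same $c$. This proves \eqref{rank}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corPic}]
Divisibility is Proposition \ref{key}(b). Apply Theorem \ref{thmB}(c) to $\nu_*\mu_\ell$. The right side is $|\ell|_E^d\,\ell^{-r}$. By \eqref{kummer}, and by \eqref{units} for the field $E_Y$, the left side is $|\ell|_{E_Y}/\#\Pic(Y)[\ell]$. So $\Pic(Y)[\ell]$ has dimension $r$ if $\ell\neq p$, and $r+d[E:\Q_p]-[E_Y:\Q_p]$ if $\ell=p$. These dimensions determine the torsion of a divisible group.
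\end{proof}

\subsection{What about open curves and non-algebraic sheaves?}
The class of the diagonal also gives a local statement.

\begin{proposition}\label{purity}
Let $y$ be a closed point of $Y$, viewed as a point of $Y^{\ad}$. Then $H^i_y(Y^{\ad},\mu_n)=0$ for $i\neq2$, and $\int\colon H^2_y(Y^{\ad},\mu_n)\to\Lambda$ is an isomorphism.
\end{proposition}

\begin{proof}
We work on $D$. Write $D\smallsetminus\{y\}$ as the union of an increasing sequence of quasi-compact open subsets, with closed complements $Z_k$. Then
$$
R\Gamma_y(D,\mu_n)=R\lim_k R\Gamma_{Z_k}(D,\mu_n).
$$
By quasi-compactness, every neighbourhood of $y$ contains some $Z_k$. Conversely each $Z_k$ is a neighbourhood of $y$. Indeed, the closure of a quasi-compact open set consists of the specializations of its points, and $y$ has no proper generization. Fix an isomorphism $\mu_n\simeq\Lambda$ on an open neighbourhood of $y$; we may assume that this neighbourhood contains all $Z_k$.

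Fix $Z=Z_k$. If $W\subset Z$ is a quasi-compact open neighbourhood of $y$, then $[\Delta]$ gives a class in $H^2_{W\times Z}(W\times D,\Lambda)$. Let $\gamma\in H^2_Z(D,\Lambda)$ be its restriction to $\{y\}\times D$. The limit of the neighbourhoods $W$ is $y=\Spa(F,\cO_F)$. We apply (Lim) to $W\times D$ and to $W\times(D\smallsetminus Z)$, and find that for small $W$
$$
[\Delta]=\pr_2^*\gamma\quad\text{in }H^2_{W\times Z}(W\times D,\Lambda).
$$
Choose $l$ with $Z_l\subset W$, and let $\alpha\in H^i_{Z_l}(D,\Lambda)=H^i_{Z_l}(D,\mu_n)$. By excision, $\pr_1^*\alpha\cup[\Delta]=\pr_1^*\alpha\cup\pr_2^*\gamma$ in $H^{i+2}_{Z_l\times Z}(D\times D,\mu)$. We enlarge the support to $D\times Z$ and apply $\Tr$. By Lemma \ref{diag}(b), the image of $\alpha$ in $H^i_Z(D,\Lambda)$ is $(\int\alpha)\,\gamma$.

So the kernels of $\int$ on the groups $H^i_{Z_k}(D,\mu_n)$ form a pro-zero system. For $i\neq2$ these kernels are the whole groups. For $i=2$ the map $\int$ is surjective, because of the class of the divisor $y$. The proposition follows.
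\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thmB}]
For (d), we may assume that $U$ is non-empty, and a resolution reduces us to elementary sheaves. Skyscrapers are clear. For $\nu_*\Lambda$ we must compare the cohomology of $\mu_n$ on $V=\nu^{-1}(U)$ and on $V^{\ad}$. The cohomologies of $Y$ and $Y^{\ad}$ agree by Theorem \ref{thmA}(a). The cohomologies with support in the finite set $Y\smallsetminus V$ agree by Proposition \ref{purity}. The localization triangles give (d).

It remains to bound $\cd_\ell(X^{\ad})$. Let $x\in X^{\ad}$ be a point of rank one, with completed residue field $\mathcal H(x)$. By Lemma \ref{dense}, the residue field of the image of $x$ in $X$ is dense in $\mathcal H(x)$. That field is either $K$ or algebraically closed. By Krasner's lemma, the absolute Galois group of $\mathcal H(x)$ is a closed subgroup of its absolute Galois group, so $\cd_\ell\mathcal H(x)\leq1$. The $\ell$-cohomological dimension of a spatial diamond is at most its Krull dimension plus the supremum of the $\ell$-cohomological dimensions of its maximal points \cite[Prop.~21.11]{ECD}. Since $|X^{\ad}|$ has dimension one, $\cd_\ell(X^{\ad})\leq2$. Equality holds because $H^2(X^{\ad},\mu_\ell)\neq0$.
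\end{proof}

\end{document}
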